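\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Isochronous potentials and the Dunkl oscillator]{Isochronous potentials in $n$ dimensions\\ and the $\mathbb{Z}_2^n$ Dunkl oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The analytic potentials on $\R^n$ whose small oscillations all have the same minimal period are determined for every $n$. No constant of motion and no separation of variables is assumed. These potentials are the orthogonal sums of blocks of three kinds. One kind, specific to $n\geq 3$, consists of algebraic potentials built on level sets of the Gaudin Hamiltonians. All analytic potential wells on the sphere that have the periods of the generic superintegrable system are obtained as a consequence. It is then shown that the $\mathbb{Z}_2^n$ Dunkl oscillator, together with its harmonic limits, and the generic system are characterized by the form of their semiclassical spectra.
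\end{abstract}
\maketitle

\section{Introduction}
This paper addresses an inverse problem for the generic superintegrable system on the sphere and for its flat counterpart, the $\mathbb{Z}_2^n$ Dunkl oscillator. The symmetries of these models force their orbits to close and their spectra to be highly degenerate. We shall start from the closed orbits, or from the spectrum, and find all the analytic potentials that produce them.

The generic system on $S^{n-1}$ and the oscillator on $\R^n$ have the potentials
\begin{equation}\label{generic}
U=\sum_{i=1}^n\frac{a_i}{X_i^2},\qquad V=\frac{|X|^2}{8}+\sum_{i=1}^n\frac{a_i}{X_i^2},\qquad a_i>0.
\end{equation}
The second is the Smorodinsky--Winternitz potential \cite{Fris}. Up to a gauge factor, its Schr\"odinger operator is $-\frac{\hbar^2}{2}\Delta_\mu+\frac18|X|^2$ acting on functions that are even in each variable, where $\Delta_\mu$ is the $\mathbb{Z}_2^n$ Laplace--Dunkl operator and $2a_i=\hbar^2\mu_i(\mu_i-1)$. De Bie, Genest, van de Vijver and Vinet \cite{DGVV} showed that the intermediate Casimir operators of $\mathfrak{su}(1,1)$ generate a higher rank Racah algebra $R(n)$ of symmetries of $\Delta_\mu$ and of the generic system. This accounts for the multiplicities $\binom{k+n-2}{n-2}$ of the energy levels on the sphere. Classically, the oscillations in $V$ all have period $2\pi$, and those of energy $E$ in $U$ all have period $\pi/\sqrt{2E}$.

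The classification theory of superintegrable systems \cite{MPW} singles out these models under the hypothesis that there are many integrals quadratic in the momenta. In two dimensions the second order systems descend from the generic one \cite{KMP}. For arbitrary dimension see \cite{KSV,Vollmer}, where associativity equations play a central part, and \cite{GGK}. These results do not say what follows from the closing of the orbits alone.

That question goes back to Huygens. With one degree of freedom, the isochronous potentials are the shears of a parabola \cite{LL,BM}. Chalykh and Veselov \cite{CV} proved that the rational ones are the harmonic potential and the case $n=1$ of $V$, and they noted how little is known in several dimensions. Multidimensional examples have been assembled from one-dimensional ones by separating variables in Cartesian or polar coordinates \cite{GKM,GK}, and superintegrable systems in elliptic coordinates have been derived from addition theorems \cite{Tsiganov}. To our knowledge, no classification is available for $n\geq3$, which is the range where the Racah algebra is non-Abelian.

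On the quantum side, isochronous potentials do not in general have equidistant spectra \cite{Dorignac,ACMP}. Potential wells have been recovered from their semiclassical spectra in dimension one \cite{CdVG}, for non-resonant frequencies under symmetry assumptions \cite{GU,Hezari}, and in the radial case \cite{DHV}. The wells considered here are completely resonant, and no symmetry is imposed.

Three results will be proved. Theorem \ref{main} lists all analytic isochronous potentials in every dimension. Theorem \ref{sphere} lists all analytic wells on the sphere with the periods of the generic system. Besides the separable deformations in polar coordinates, this list contains an algebraic deformation of \eqref{generic} with $n-1$ further parameters. Theorem \ref{quantum} and its corollary show that none of the deformations retains the spectrum of \eqref{generic}. The spectrum alone therefore implies the presence of the Racah algebra, which is a converse to \cite{DGVV}.

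The outline is the following. In Section 2, potentials are encoded by a shear function. In Section 3, three families of isochronous potentials are constructed and the classification is stated. In Section 4, the obstructions to isochrony are expressed through transvectants. The classification is proved in Section 5. The sphere and the quantum problem are treated in Section 6, and Section 7 concludes.

\section{Isochronous potentials and shear functions}
Let $V(x)=\frac12|x|^2+W(x)$, with $W=O(|x|^3)$, be real analytic near $0\in\R^n$. We call $V$ \emph{isochronous} if all solutions of $\ddot x=-\nabla V(x)$ close to the equilibrium are $2\pi$-periodic. The normalization of the Hessian costs nothing. Indeed, if all non-constant motions near an equilibrium have minimal period $2\pi$, the flow is a circle action, and Bochner's linearization theorem shows that all frequencies equal $1$.

Isochrony means that the analytic time $2\pi$ map is the identity. It is thus enough to verify it on an open subset of a small ball of phase space. It also amounts to polynomial equations for the Taylor coefficients of $V$, so it makes sense for formal series and is preserved by coefficientwise limits. The homogeneous part of degree $k$ of a series $F$ is written $F_k$. The least $k$ with $F_k\neq0$ is the \emph{order} of $F$.

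\begin{lemma}\label{shear}
There is a unique analytic function $K(z)=O(|z|^3)$ such that
\begin{equation}\label{K}
V\big(z+\nabla K(z)\big)=\tfrac12|z|^2 .
\end{equation}
The map $K\mapsto W=W[K]$ is bijective on analytic germs and on formal series, and $W_k+kK_k$ depends only on $K_3,\dots,K_{k-1}$.
\end{lemma}
\begin{proof}
The unstable manifold of the Hamiltonian $\frac12|p|^2-V$ is an analytic Lagrangian graph $p=\nabla S(x)$ with $S=\frac12|x|^2+O(|x|^3)$ and $|\nabla S|^2=2V$. The Legendre transform of $S$ is $\frac12|z|^2+K(z)$. The other claims follow upon expanding \eqref{K}.
\end{proof}

We call $K$ the \emph{shear function} of $V$, and we say that $K$ or $W$ is isochronous when $V$ is. An \emph{orthogonal sum} is a sum of functions of the projections on mutually orthogonal subspaces. The map $K\mapsto W[K]$ respects orthogonal sums, and such a sum is isochronous exactly when its summands are. With $x=z+\nabla K(z)$, $p=\dot x$ and $w=z+ip$, the equations of motion read
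\begin{equation}\label{motion}
\dot w=-iMw,\qquad M=(1+K''(z))^{-1}.
\end{equation}

For real $e\neq0$ and $\tau$, let $k_{e,\tau}(z)=z^3/6e+\cdots$ be the odd solution of
\[
2ek'+\tau k'^2=z^2 .
\]
The potential of $k_{e,1}$ is $\frac18(X-e^2/X)^2$ with $X=x+e$. Up to a translation and an additive constant, the Dunkl oscillator \eqref{generic} therefore has the shear function $\sum_ik_{e_i,1}(z_i)$, where $e_i^4=8a_i$.

\section{Three families of isochronous potentials}

\subsection{Gaudin blocks}
Fix distinct real numbers $\varepsilon_i$, non-zero real numbers $v_i$, and $\sigma\in\R$. Consider the equations
\begin{equation}\label{gaudin}
C_i^2-\sigma z_i^2-\sum_{j\neq i}\frac{(z_iC_j-z_jC_i)^2}{\varepsilon_i-\varepsilon_j}=v_i^2,\qquad i=1,\dots,n.
\end{equation}
Up to a constant factor, the squares in the sum are the principal symbols of the two-index generators of $R(n)$. The left-hand sides are the classical Gaudin Hamiltonians, which are in involution for $\sum dz_i\wedge dC_i$ \cite{Gaudin,Moser}. The solution near $(z,C)=(0,v)$ is therefore $C=v+c(z)$ with $c=\nabla K$, and $K=O(|z|^3)$ is odd.

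Put $(x,x')=(x,x')_\lambda=\sum_ix_ix_i'/(\lambda-\varepsilon_i)$. On taking residues, \eqref{gaudin} is seen to be equivalent to
\begin{equation}\label{lax}
\big(\sigma+(C,C)\big)\big(1-(z,z)\big)+(z,C)^2=\sigma+(v,v).
\end{equation}
With $D=\diag(\varepsilon_i)$, the left-hand side equals
\[
\det\begin{pmatrix}D+zz^T-\lambda&C\\ C^T&\sigma\end{pmatrix}\Big/\det(D-\lambda).
\]
This gives a description free of coordinates, in which $D$ is any symmetric matrix with cyclic vector $v$. If $\sigma\neq0$, set $\tau=1/\sigma$, $e=\tau v$ and $D_0=D-\tau vv^T$. The condition becomes
\begin{equation}\label{G1}
D_0+zz^T-ec^T-ce^T-\tau cc^T\quad\text{has the same spectrum as }D_0 .
\end{equation}
Here $D_0$ is any symmetric matrix with cyclic vector $e$. The Taylor coefficients of the solution $c$ are polynomial in $\tau$, and we allow $\tau=0$ as well. If $\sigma=0$, the condition becomes
\begin{equation}\label{G2}
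|C|=|v|,\quad\text{and the compression of $D+zz^T$ to $C^\perp$ has constant spectrum.}
\end{equation}
For $n\geq3$, a function $K$ defined by \eqref{G1} or \eqref{G2} will be called a \emph{Gaudin block}.

\begin{proposition}
Gaudin blocks are isochronous.
\end{proposition}
\begin{proof}
The Taylor coefficients of the solution of \eqref{gaudin} are polynomial in $\sigma$, and the case $\tau=0$ is a limit. We may thus assume that $h=1-\sigma>0$. Put $X=z+C=x+v$ and $f(\lambda)=(v,v)-h$. Then \eqref{lax} reads
\begin{equation}\label{lax2}
\big(1-(z,X)\big)^2-\big((X,X)-h\big)\big((z,z)-1\big)=1+f .
\end{equation}
The function $f$ has $n$ simple real zeros $\lambda_k^0$. The nearby roots $\lambda_k$ of $(X,X)=h$ are Jacobi's elliptic coordinates. Since $\partial X_i/\partial\lambda_k=X_i/(2(\lambda_k-\varepsilon_i))$, their conjugate momenta are $p_k=\frac12(p,X)_{\lambda_k}$. By \eqref{lax2}, one has $(z,X)_{\lambda_k}=g(\lambda_k)$ with $g=1-\sqrt{1+f}$. The function
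\[
Q(\lambda)=(p,X)^2+(z,X)^2-\big((X,X)-h\big)\big((p,p)+(z,z)\big)
\]
has at most simple poles, located at the $\varepsilon_i$. It behaves as $2hH/\lambda$ at infinity, where $H=\frac12(|p|^2+|z|^2)$ is the energy. Moreover
\[
4p_k^2+g(\lambda_k)^2=Q(\lambda_k),\qquad k=1,\dots,n .
\]
These are St\"ackel separation relations, so the residues of $Q$ are commuting integrals. When the values $Q(\lambda_k^0)$ are small, positive and close to one another in ratio, the relations define $n$ small ovals whose product is a Liouville torus. Its actions are
\[
I_k=-\frac1{4\pi i}\oint g\sqrt{1-Q/g^2}\,d\lambda=\sum_{s\geq1}\gamma_s\Res_{\lambda_k^0}\,Q^sg^{1-2s},\qquad \gamma_1=\frac14,
\]
where the contour is a fixed small circle about $\lambda_k^0$ and the $\gamma_s$ come from the binomial series.

The function $\tilde g=1+\sqrt{1+f}$ is regular and non-zero at $\lambda_k^0$. In the residue one may hence replace $g^{1-2s}$ by
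\[
g^{1-2s}+\tilde g^{1-2s}=-\frac{g^{2s-1}+\tilde g^{2s-1}}{f^{2s-1}} .
\]
The numerator is a polynomial of degree $s-1$ in $f$, so this is a combination of $f^{-s},\dots,f^{1-2s}$. Its product with $Q^s$ is rational in $\lambda$, regular at the $\varepsilon_i$, and $O(\lambda^{-s})$ at infinity. The sum of the residues at the $\lambda_k^0$ thus vanishes for $s\geq2$. For $s=1$ the product is $-2Q/f\sim4H/\lambda$. It follows that $H=I_1+\dots+I_n$, and all frequencies equal $1$ on an open set.
\end{proof}

\subsection{Developable blocks}
The two remaining families rest on the following observation.

\begin{lemma}\label{retrace}
Suppose that $\dot Y=b(t)s(t)\mathcal X(Y)$ and $s(t)^2=\phi(Y(t))$, where $\mathcal X$ is an analytic vector field and $b>0$. If $t_0<t_1<t_2$ are consecutive simple zeros of $s$, then $Y(t_2)=Y(t_0)$.
\end{lemma}
\begin{proof}
One has $Y(t)=Y^*(\vartheta(t))$, where $Y^*$ is an integral curve of $\mathcal X$ and $\dot\vartheta=bs$. The function $\vartheta$ is strictly monotone on $[t_0,t_1]$ and on $[t_1,t_2]$, in opposite senses. So $\vartheta(t_0)$ and $\vartheta(t_2)$ lie on the same side of $\vartheta(t_1)$, and each is the nearest zero of $\phi\circ Y^*$ on that side.
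\end{proof}
In both applications $s$ is a function of $z$ with $s(0)=0$ and $ds(0)\neq0$. For an open set of arbitrarily small initial data, $s(t)$ is then close to a sinusoid. Its zeros are simple and $t_2-t_0$ is close to $2\pi$.

Let $c(r)$ be an analytic curve in $\R^n$ with $c(0)=0$ and $c'(r)=f(r)\nn(r)$, where $\nn$ is an analytic unit vector. Define the odd function $s(z)$ by $s=\nn(s^2)\cdot z$. Then $\nabla s=\nn/(1-2s\,\nn'\cdot z)$, so the Jacobian of $c(s^2)$ is a multiple of $\nn\nn^T$. There is therefore an odd function $K$ with
\begin{equation}\label{dev}
\nabla K(z)=c\big(s(z)^2\big).
\end{equation}
We call it a \emph{developable block}. For $n=1$ these are all the odd functions $K=O(z^3)$, which give the classical shears.

\begin{proposition}
Developable blocks are isochronous.
\end{proposition}
\begin{proof}
Put $b=2/(1-2s\,\nn'\cdot z+2sf)$, $r=s^2$, $q=\nn\cdot p$ and $\omega=e^{it}w$. Then $M=1-bsf\,\nn\nn^T$ and $\dot s=bq/2$. From \eqref{motion} and from the derivative of the identity $q^2+r=|\nn\cdot\omega|^2$ one gets
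\[
\dot\omega=bs\cdot if\,(\nn\cdot\omega)\nn,\qquad \dot r=bs\cdot q,\qquad
\dot q=bs\cdot\Big(\operatorname{Re}\big[(\nn'\cdot\omega)(\nn\cdot\bar\omega)\big]-\tfrac12\Big).
\]
By Lemma \ref{retrace}, $\omega$ and $q$ take the same values at $t_0$ and $t_2$. At both times $\nn(0)\cdot w=iq\neq0$. Hence $e^{i(t_2-t_0)}=1$ and $w(t_2)=w(t_0)$.
\end{proof}

\subsection{Planar blocks}
Let $n=2$, $0\neq e\in\R^2$ and $\tau\in\R$. A \emph{planar block} is an odd solution $K=O(|z|^3)$ of
\begin{equation}\label{HJ}
2e\cdot\nabla K+\tau|\nabla K|^2=|z|^2 .
\end{equation}
By the Cauchy--Kovalevskaia theorem, the restriction of $K$ to the line $e^\perp$ is an arbitrary odd analytic function of order at least $3$. Note that in any dimension \eqref{HJ} follows from \eqref{G1} by taking the trace.

\begin{proposition}
Planar blocks are isochronous.
\end{proposition}
\begin{proof}
For fixed Cauchy data the Taylor coefficients of $K$ are polynomial in $\tau$. We may thus take $\tau=\theta^{-2}$ with $\theta>0$. Let $\zeta=\theta e+\nabla K/\theta$ and $\Lambda=K''/\theta$. By \eqref{HJ}, $|\zeta|^2-|z|^2$ is a positive constant. Differentiating twice gives $\Lambda\zeta=z$ and $\partial_\zeta\Lambda=1-\Lambda^2$. Consequently $s=z\wedge\zeta$ is constant along the vector field $\zeta$, and the traceless part of $\Lambda$ obeys $\partial_\zeta\Lambda_0=-(\tr\Lambda)\Lambda_0$.

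On the transversal line $e^\perp$, the function $s$ is a coordinate and $\Lambda_0$ is odd in $s$. Its zero is simple, because $\zeta\wedge\Lambda_0\zeta=-s$. Hence, near the origin, $\Lambda_0$ is a positive multiple of $s\,(\Pi(s^2)-\frac12)$, where $\Pi$ is an analytic family of rank one projections. It follows that
\[
\Lambda M=\mu+bs\,\Pi(s^2),\qquad M=1-\theta\Lambda M,
\]
with scalar functions $b>0$ and $\mu=O(|z|)$.

Let $w'=\zeta+ip$. Since $Mz=\Lambda M\zeta$, one has $\dot w'=-i\Lambda Mw'$. With $\dot\varphi=\mu$, $\omega=e^{i(t-\theta\varphi)}w$ and $\omega'=e^{i\varphi}w'$, this yields
\[
\dot\omega=bs\cdot i\theta\,\Pi\omega,\qquad\dot\omega'=-bs\cdot i\,\Pi\omega',\qquad s^2=-\det\operatorname{Re}(\omega'\omega'^*-\omega\omega^*).
\]
By Lemma \ref{retrace}, $w(t_2)=e^{-i\psi}w(t_0)$ and $w'(t_2)=e^{-i\psi'}w'(t_0)$, where $\psi+\theta\psi'=t_2-t_0$ and $\psi'$ is small. These two vectors have the same imaginary part, so that at time $t_0$
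\[
(\cos\psi-\cos\psi')\,p=z\sin\psi-\zeta\sin\psi' .
\]
At that time $z$ is parallel to $\zeta$ and $p$ is not. Both sides therefore vanish. As $|z|<|\zeta|$, we get $\psi'=0$ and $t_2-t_0=\psi=2\pi$.
\end{proof}

The definitions of developable and planar blocks also apply to formal data. Every jet of such a block is the jet of an analytic one, so formal blocks are isochronous too. There are no other examples.

\begin{theorem}\label{main}
An analytic potential $V=\frac12|x|^2+O(|x|^3)$ on $\R^n$ is isochronous if and only if its shear function is an orthogonal sum of developable, planar and Gaudin blocks. The same holds for formal series.
\end{theorem}

Sufficiency has just been shown. Necessity occupies the next two sections.

\section{The reduced action}

\subsection{Expansion in trees}
We use a standard Lyapunov--Schmidt reduction. Let $x_0(t)=ae^{it}+be^{-it}$ with $a,b\in\mathbb C^n$. Denote by $\langle\,\cdot\,\rangle$ the mean over a period, and abbreviate $\langle F(x_0)\rangle$ to $\langle F\rangle$. Let $\mathcal G$ multiply $e^{ikt}$ by $(1-k^2)^{-1}$ for $k\neq\pm1$ and annihilate $e^{\pm it}$. The equation $x_1=-\mathcal G\nabla W(x_0+x_1)$ has a unique solution as a formal series of order at least $2$ in $(a,b)$. Define
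\[
A(W)=\big\langle W(x_0+x_1)+\tfrac12x_1\cdot(\ddot x_1+x_1)\big\rangle .
\]
By invariance under time translations, the terms of $A(W)$ have equal degrees in $a$ and $b$.

\begin{lemma}
The series $W$ is isochronous if and only if $A(W)=0$.
\end{lemma}
\begin{proof}
The expression defining $A$ is stationary in $x_1$, so its gradients in $a$ and $b$ are $\langle e^{\pm it}\nabla W(x_0+x_1)\rangle$. Hence $A=0$ exactly when $x_0+x_1$ solves the equation of motion. In that case it is the general solution, because its initial data depend invertibly on $(a,b)$. Conversely, if the general solution is periodic, it can be parametrized by its first harmonics and must then equal $x_0+x_1$.
\end{proof}

Solving for $x_1$ by iteration writes $A(W)$ as a sum over trees. A vertex carries a derivative of some $W_k$ at $x_0$, and an edge contracts two derivatives by means of the Euclidean metric and $-\mathcal G$. A tree whose vertices have degrees $k_1,k_2,\dots$ contributes in degree $2+\sum(k_i-2)$. The trees with one or two vertices give
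\[
\langle W\rangle+\tfrac12B(W,W),\qquad B(F,G)=-\big\langle\nabla F(x_0)\cdot\mathcal G\nabla G(x_0)\big\rangle .
\]

Split the coordinates into $x_i$, $i\in I$, and the remaining ones $y$. Two forms $F$ and $G$ are called \emph{linked} if some $x_i$ with $i\in I$ occurs in both, or if $\nabla_yF(x)\cdot\nabla_yG(x')\not\equiv0$.

\begin{lemma}\label{super}
Let $W^0=\sum_{i\in I}w_i(x_i)$ be isochronous of order $d$, and let $F^1,\dots,F^r,R$ have order greater than $d$. Suppose that $k+l-2\geq N$ whenever $F^\alpha_k$ and $F^\beta_l$ are linked and $\alpha\neq\beta$. Suppose also that $R_k=0$ for even $k<N$ and for odd $k<N+2-d$. Then, modulo degrees greater than $N$,
\begin{multline}\label{sup}
A\Big(W^0+\sum_\alpha F^\alpha+R\Big)=\sum_\alpha A(W^0+F^\alpha)+\sum_{\alpha<\beta}\ \sum_{k+l=N+2}B(F^\alpha_k,F^\beta_l)\\
+\langle R_N\rangle+B(W^0_d,R_{N+2-d}).
\end{multline}
\end{lemma}
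\begin{proof}
By counting degrees, the trees containing $R$ give the last two terms. Those built from $W^0$ and a single $F^\alpha$ give the first sum. Any other tree contains vertices $F^\alpha_k$ and $F^\beta_l$, $\alpha\neq\beta$, joined by a path whose inner vertices come from $W^0$. All the edges at a vertex $w_i$ carry the index $i$, so the tree vanishes unless $F^\alpha_k$ and $F^\beta_l$ are linked. Its degree is at least $k+l-2$, with equality only if it has no other vertex.
\end{proof}

\subsection{Transvectants}
Let $S^k$ be the space of forms of degree $k$, and view $S^k\otimes S^l$ as polynomials $\Psi(x,x')$. For auxiliary vectors $\xi,\eta$, the $r$-th transvectant is
\[
\Omega^r\Psi=(\partial_\xi\partial'_\eta-\partial_\eta\partial'_\xi)^r\Psi\big|_{x'=x}.
\]
It applies in particular to the homogeneous parts of $A(W)$, with $(a,b)$ in place of $(x,x')$. For linear forms put $[\ell,\ell']=\ell(\xi)\ell'(\eta)-\ell(\eta)\ell'(\xi)$, and let $D_\ell$ be the derivation with $D_\ell\ell'=[\ell,\ell']$. With $\ell^{(k)}=\ell^k/k!$, one has
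\begin{equation}\label{power}
\Omega^r(\ell^{(k)}\otimes g)=\ell^{(k-r)}D_\ell^rg .
\end{equation}
Finally, set $T_j(F,G)=\sum_{i=1}^n\Omega^{2j}(\partial_iF\otimes\partial_iG)$. This vanishes if $F$ or $G$ has degree at most $2j$.

\begin{lemma}\label{trans}
The map $F\mapsto\langle F\rangle$ is injective on forms of even degree, and $\Omega^{2j}\langle F\rangle=0$ for $j\geq1$. If $F$ and $G$ have odd degrees $k$ and $l$, then
\[
\Omega^{2j}B(F,G)=\gamma\,T_j(F,G),\qquad\gamma=\gamma(j,k,l)\neq0 .
\]
\end{lemma}
\begin{proof}
The average $\langle F\rangle$ is a non-zero multiple of a polarization of $F$, which gives the first two claims. On $\pi$-periodic functions, $\mathcal Gf(t)=\frac12\int_0^\pi|\sin(t-t')|f(t')\,dt'$. Thus $B(F,G)$ is a fixed non-zero multiple of $L(\sum_i\partial_iF\otimes\partial_iG)$, where
\[
L\Psi=\int_0^\pi\!\!\int_0^\pi|\sin(t-t')|\,\Psi\big(x_0(t),x_0(t')\big)\,dt\,dt' .
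\]
The map $L:S^{k-1}\otimes S^{l-1}\to S^m\otimes S^m$, where $2m=k+l-2$, is $GL_n$-equivariant. By Pieri's rule, both spaces are multiplicity-free sums of modules with highest weights $(2m-r,r)$. The map $\Omega^r$ projects on the $r$-th of these, which occurs once in its target. Hence $\Omega^{2j}L$ is proportional to $\Omega^{2j}$.

It remains to see that $L$ does not kill the highest weight vector $(x_1x_2'-x_2x_1')^{2j}x_1^{k-1-2j}x_1'^{\,l-1-2j}$. Its image is a non-zero multiple of $(a_1b_2-a_2b_1)^{2j}(a_1b_1)^{m-2j}$ times
\[
\iint|\sin(t-t')|^{2j+1}\cos^{k-1-2j}t\,\cos^{l-1-2j}t'\,dt\,dt'.
\]
This integral is positive, since the powers of the cosines are even.
\end{proof}

\section{Proof of the classification}
Let $K\neq0$ be an isochronous formal series of order $d$, and let $W=W[K]$.

\subsection{The lowest term}
The algebraic part of the next lemma is a form of the characterization of orthogonally decomposable tensors in \cite{BDHR}.

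\begin{lemma}\label{lowest}
The order $d$ is odd, and in suitable orthonormal coordinates $K_d=\sum_{i\in I}c_iz_i^d$ with all $c_i\neq0$.
\end{lemma}
\begin{proof}
Since $\langle W_d\rangle=0$, the degree $d$ is odd. In degree $2d-2$ one has $\langle W_{2d-2}\rangle+\frac12B(W_d,W_d)=0$, so $T_j(K_d,K_d)=0$ for all $j\geq1$. The odd transvectants of $\sum_i\partial_iK_d\otimes\partial_iK_d$ vanish by symmetry. If $S$ is the polarization of $\nabla K_d$, it follows that $S(x_1,\dots,x_{d-1})\cdot S(x_1',\dots,x'_{d-1})$ is symmetric in all its $2d-2$ vector arguments.

Let $v$ maximize $K_d$ on the unit sphere. Write $S(v,\dots,v)=\lambda v$, with $\lambda>0$, and $S(v,\dots,v,x)=\lambda\Pi x$. The symmetry gives $\Pi^2=\Pi$, and maximality gives $(d-1)\Pi\leq1$ on $v^\perp$. Hence $\Pi=0$ on $v^\perp$. For $x\perp v$ the symmetry now yields
\[
\lambda v\cdot S(x,x_2,\dots)=S(v,\dots,v,x)\cdot S(v,x_2,\dots)=0.
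\]
So $K_d$ is the sum of a multiple of $(v\cdot z)^d$ and a form on $v^\perp$, and one concludes by induction.
\end{proof}

The remaining coordinates are denoted by $y$, and $Z$ is the subspace that they parametrize. If $d=3$, write $c_i=1/6e_i$ with $e_i>0$, and put $u_i=z_i/e_i$ and $m_i=e_i^2$. Then
\[
K_3=\sum_{i\in I}m_iu_i^{(3)},\qquad\nabla u_i\cdot\nabla u_j=\delta_{ij}/m_i .
\]
If $d\geq5$, put $u_i=z_i$. Let $\ell_{ij}=u_i-u_j$ and $P_{ij}=[u_i,u_j]$. The same letters are used for these linear forms in the variable $x$. For odd $k>d$, let $\mathcal N_k$ be the space of forms
\begin{equation}\label{kernel}
\sum_{i\in I}(a_iu_i+\nu_i\cdot y)u_i^{k-1}+\sum_{i<j}b_{ij}\ell_{ij}^k+\phi(y),
\end{equation}
where $a_i,b_{ij}\in\R$, $\nu_i\in Z$, $\phi$ is a form of degree $k$, and $b_{ij}=0$ if $d\geq5$.

\begin{lemma}\label{linear}
Let $\delta$ be a form of odd degree $k>d$. If $B(K_d,\delta)=\langle F\rangle$ for some $F$, then $\delta\in\mathcal N_k$. If two isochronous shear functions with lowest term $K_d$ first differ in degree $k$, then $k$ is odd and their difference in that degree lies in $\mathcal N_k$.
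\end{lemma}
\begin{proof}
By Lemma \ref{trans}, $T_j(K_d,\delta)=0$ for $j\geq1$. For $j=1$ this reads
\[
\sum_{i\in I}\sum_{r,s}c_iz_i^{d-3}[z_i,z_r][z_i,z_s]\,\partial_i\partial_r\partial_s\delta=0 .
\]
Separate the terms according to the coordinates of $\xi$ and $\eta$ that occur. For $i\in I$ one finds $\partial_i\partial_r\partial_s\delta=0$ whenever $i,r,s$ are distinct or $r=s\notin I$. For distinct $i,j\in I$, the form $g=\partial_i\partial_j\delta$ thus depends only on $z_i$ and $z_j$, and it satisfies
\[
c_iz_i^{d-3}\partial_jg+c_jz_j^{d-3}\partial_ig=0.
\]
It is therefore a multiple of $(c_iz_i^{d-2}-c_jz_j^{d-2})^s$, where $s(d-2)=k-2$, and it vanishes unless $s$ is an integer. This gives \eqref{kernel} for $d=3$.

For $d\geq5$, restrict $\xi$ and $\eta$ to the $(i,j)$-plane in $T_{(d-1)/2}(K_d,\delta)=0$. This gives $c_i\partial_j^{d-2}g+c_j\partial_i^{d-2}g=0$. At $z_j=0$ the left-hand side carries the factor $\binom{s(d-2)}{d-2}-s$, which is positive for $s\geq2$. Hence $g=0$.

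For the last claim, let $\delta$ be the first difference. Subtracting the two equations $A=0$ gives $\langle\delta\rangle=0$ in degree $k$. In degree $k+d-2$ it shows that $B(K_d,\delta)$ is an average.
\end{proof}

\subsection{Exact deformations}\label{exact}
Let $K^0=\sum_{i\in I}k_i(z_i)$ and $W^0=W[K^0]$. Here $k_i=c_iz_i^d$ if $d\geq5$, and $k_i=k_{e_i,\tau_i}$ if $d=3$, with numbers $\tau_i$ to be chosen. We attach series $F^i$ and $F^{ij}$ to the terms of \eqref{kernel}.

Fix $i\in I$ and let $\mathbf e$ be the $i$-th basis vector. Consider the developable block with curve
\[
c(s^2)=k_i'(s)\mathbf e+\sum_k s^{k-1}v_k,
\]
where $k>d$ is odd and $v_k\in\R\mathbf e+Z$. Let $F^i$ be its series $W$ minus $W[k_i]$. Adding $a\mathbf e+\nu$ to $v_k$ changes $\nn$, to leading order, by a multiple of $s^{k-d}\nu$. By \eqref{dev}, the gradient of the block then changes first in degree $k-1$, by $(a\mathbf e+\nu)z_i^{k-1}$ plus a multiple of $(\nu\cdot y)z_i^{k-2}\mathbf e$. So the block changes first by $(az_i/k+\nu\cdot y)z_i^{k-1}$. After rescaling the parameters, one obtains
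\begin{equation}\label{Fi}
F^i_k=(a_{i,k}u_i+\nu_{i,k}\cdot y)u_i^{k-1}+\big(\text{a polynomial in $u_i$ and the $\nu_{i,l}\cdot y$, $l<k$}\big).
\end{equation}
Here $a_{i,k}$ and $\nu_{i,k}$ are free for odd $k>d$ and zero otherwise. The last term depends only on the parameters with $l<k$, and it vanishes if they do. One has $A(W^0+F^i)=0$.

Now let $d=3$ and $i<j$. The function $k_{e_i,\tau_i}(z_i)+k_{e_j,\tau_i}(z_j)$ is a planar block with $e=(e_i,e_j)$ and $\tau=\tau_i$. Let $F^{ij}$ be the change in its series $W$ when its Cauchy data are modified in odd degrees $k\geq5$. By \eqref{HJ}, the parameter of degree $k$ first appears in $F^{ij}$ as an arbitrary multiple of $\ell_{ij}^k$. If $\tau_i=\tau_j$, then $A(W^0+F^{ij})=0$.

If $\tau_i\neq\tau_j$ and $F^{ij}\neq0$, we call $F^{ij}$ \emph{defective}. Let $q$ be its order. The series $W[k_{e_j,\tau_j}]-W[k_{e_j,\tau_i}]$ starts with a non-zero multiple of $u_j^5$. Apply Lemma \ref{super} to this series and $F^{ij}$, over the base in which $\tau_j$ is replaced by $\tau_i$. It shows that $A(W^0+F^{ij})$ has order $q+3$, and that
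\begin{equation}\label{defect}
\Omega^4A(W^0+F^{ij})_{q+3}=\gamma P_{ij}^4\,\ell_{ij}^{\,q-5},\qquad\gamma\neq0 .
\end{equation}

\subsection{The quintic term}
In this subsection $d=3$. Comparing $K$ with $K_3$, which is itself isochronous, Lemma \ref{linear} gives $K_4=0$ and
\begin{equation}\label{K5}
K_5=\sum_im_i\Big(\alpha_iu_i^{(5)}+(\nu_i\cdot y)u_i^{(4)}\Big)+\sum_{i<j}m_im_j\beta_{ij}\ell_{ij}^{(5)}+\phi(y),
\end{equation}
where we set $\beta_{ji}=-\beta_{ij}$.

\begin{lemma}
One has $\partial_{\nu_i}\phi=0$, and for distinct $i,j,k\in I$
\begin{gather}
\beta_{ij}\beta_{ik}+\beta_{jk}\beta_{ji}+\beta_{ki}\beta_{kj}=0,\label{E1}\\
\beta_{ij}(\nu_i-\nu_j)=0,\qquad\beta_{ij}(\alpha_i-\alpha_j)+\nu_i\cdot\nu_j=0.\label{E2}
\end{gather}
\end{lemma}
\begin{proof}
Take all $\tau_i=0$ and write $W=W^0+\sum F^i+\sum F^{ij}-5\phi+R$ with $R$ of order at least $6$. Lemma \ref{super} with $N=6$ gives $R_6=0$. Now use it with $N=8$ and apply $\Omega^4$, which removes the terms in $R$. One has $T_2(F^{ij}_5,F^{ij}_5)=0$ by \eqref{power}, and $T_2(F^i_5,F^i_5)=0$ because $F^i_5$ has degree at most one in $y$. The result is therefore $T_2(K_5,K_5)=0$. By \eqref{power}, half of this expression is
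\begin{align*}
&\sum_{i<j<k}m_im_jm_k\,(\beta_{ij}\beta_{ik}+\beta_{jk}\beta_{ji}+\beta_{ki}\beta_{kj})\,[\ell_{ij},\ell_{ik}]^4\\
&\quad+\sum_{i<j}m_im_j\Big(\big(\beta_{ij}(\alpha_i-\alpha_j)+\nu_i\cdot\nu_j\big)P_{ij}^4-4\beta_{ij}P_{ij}^3\,[(\nu_i-\nu_j)\cdot y,\ell_{ij}]\Big)\\
&\quad+\sum_im_iD_{u_i}^4\partial_{\nu_i}\phi+\tfrac12T_2(\phi,\phi).
\end{align*}
The monomials in $\xi,\eta$ that involve three, two and one indices of $I$ give in turn \eqref{E1}, \eqref{E2} and $\partial_{\nu_i}\phi=0$.
\end{proof}

By \eqref{E1}, the relation ``$i=j$ or $\beta_{ij}\neq0$'' is an equivalence on $I$. Within a class, \eqref{E1} says that $1/\beta_{ij}$ is a cocycle, so $\beta_{ij}=3/(\rho_i-\rho_j)$ with distinct real $\rho_i$. By \eqref{E2}, the vector $\nu_i=\nu$ and the number $\alpha_i+|\nu|^2\rho_i/3$ are constant on the class. Call $\Gamma$ a \emph{Gaudin class} if $|\Gamma|\geq3$, or if $|\Gamma|=2$ and $\nu\neq0$.

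\begin{lemma}\label{jets}
For each Gaudin class $\Gamma$, the terms of $K_3+K_5$ with indices in $\Gamma$ form the $5$-jet of a Gaudin block on the span of $\nu$ and the axes $i\in\Gamma$.
\end{lemma}
\begin{proof}
Let $\Delta=O(|z|^2)$ be a perturbation of $\diag(\rho_i)$ that preserves the eigenvalues. Then
\begin{equation}\label{pert}
\Delta_{ii}+\sum_{j\neq i}\frac{\Delta_{ij}^2}{\rho_i-\rho_j}=O(|z|^6).
\end{equation}
Take $D_0=\diag(\rho_i)$ in \eqref{G1}. In lowest order, \eqref{pert} gives $\partial K/\partial z_i=z_i^2/2e_i$, and so $\Delta_{ij}=-e_ie_j\ell_{ij}^2/2$. The next order gives \eqref{K5} with
\[
\alpha_i=-3\tau,\qquad\nu_i=0,\qquad\beta_{ij}=3/(\rho_i-\rho_j).
\]

In \eqref{G2}, write $z=(z',y)$ and $c=(c',c_y)$, and take
\[
v=(0,\kappa),\qquad D=\begin{pmatrix}\diag(\rho_i)&\kappa e\\ \kappa e^T&\rho_0\end{pmatrix}.
\]
The condition $|C|=|v|$ gives $c_y=-|c'|^2/2\kappa+O(|z|^6)$. Parametrize $C^\perp$ by its projection on $y=0$. The form $D+zz^T-\lambda$ then becomes $\diag(\rho_i)-\lambda+\Delta$ with
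\[
\Delta=z'z'^T-ec'^T-c'e^T-\frac y\kappa(z'c'^T+c'z'^T)+\frac{\rho_0-\lambda}{\kappa^2}c'c'^T+O(|z|^6).
\]
Equation \eqref{pert} at $\lambda=\rho_i$ gives the same cubic term as before, and \eqref{K5} with
\[
\alpha_i=3(\rho_0-\rho_i)/\kappa^2,\qquad\nu_i=-3/\kappa,\qquad\beta_{ij}=3/(\rho_i-\rho_j),\qquad\phi=0.
\]
The two computations cover the cases $\nu=0$ and $\nu\neq0$.
\end{proof}

\subsection{The higher terms}
If $d=3$, choose $\tau_i=-\alpha_i/3$, so that $K^0$ accounts for the terms $\alpha_iu_i^{(5)}$ of \eqref{K5}. For each Gaudin class let $F^\Gamma$ be the series $W$ of the block in Lemma \ref{jets}, minus $\sum_{i\in\Gamma}W[k_i]$. For even $k$ let $\mathcal N_k$ be the space of forms in $y$ alone. For every $k>d$, fix a complement of $\mathcal N_k$ consisting of forms that vanish on $Z$. Choosing the parameters of Section \ref{exact} degree by degree, one can write
\begin{equation}\label{decomp}
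W=W^0+\sum_\Gamma F^\Gamma+\sum_{i<j}F^{ij}+\sum_iF^i+F^Z(y)+R,
\end{equation}
where each $R_k$ lies in the chosen complement and $F^Z$ and $R$ have order greater than $d$. The series $F^\Gamma$ and $F^{ij}$ are absent if $d\geq5$. If $d=3$, the previous subsection gives three facts.
\begin{enumerate}[(a)]
\item $F^{ij}$ has order $5$ only if $\{i,j\}$ is a class that is not a Gaudin class, and it is then not defective.
\item $a_{i,5}=0$, and $F^i_5\neq0$ only if $\{i\}$ is a class.
\item No two quintic terms of different summands $F$ are linked.
\end{enumerate}

Let $N$ be the least of the following numbers:
\begin{itemize}
\item $k+l-2$, for linked terms of degrees $k$ and $l$ in different summands $F$;
\item the orders of the series $A(W^0+F)$;
\item $k$, for even $k$ with $R_k\neq0$, and $k+d-2$, for odd $k$ with $R_k\neq0$.
\end{itemize}

\begin{proposition}\label{infinite}
One has $N=\infty$.
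\end{proposition}
\begin{proof}
Suppose that $N$ is finite. A linked pair or a defective $F^{ij}$ that attains $N$ will be called \emph{critical}. The main task is to show that nothing is critical. For this task we may assume that $N\geq10$ when $d=3$, by (a) and (c).

We first describe the critical pairs. If two summands share an index of $I$, their lowest terms are linked, so only these can be critical. Their degrees are odd. To treat links through $y$, extend the notation of \eqref{Fi}: for $i$ in a Gaudin class $\Gamma$, let $\nu_{i,5}$ be the coefficient of $u_i^4$ in $\nabla_yF^\Gamma_5$. By \eqref{Fi} and induction on $k+l$,
\begin{equation}\label{orth}
\nu_{i,k}\cdot\nu_{j,l}=0\quad\text{and}\quad\partial_{\nu_{i,k}}F^Z_l=0\qquad\text{for }k+l<N+2,
\end{equation}
where the two vectors in the first equation belong to different summands. Hence, for $k+l=N+2$, only the terms $(\nu_{i,k}\cdot y)u_i^{k-1}$ and $F^Z_l$ enter the contractions in $y$.

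Here too the degrees are odd. Indeed, $A(F^Z)=A(W^0+F^Z)$ vanishes in degree $l<N$, so $\langle F^Z_l\rangle$ is a sum of trees in the lower terms of $F^Z$. By \eqref{orth} it is invariant under translations of $a$ and $b$ along $\nu_{i,k}$. For even $l$ this forces $\partial_{\nu_{i,k}}F_l^Z=0$.

Apply $\Omega^{d+1}$ to the part of degree $N$ of \eqref{sup}, and put $T=T_{(d+1)/2}$. By Lemma \ref{trans} the terms in $R$ disappear. What remains is a vanishing sum of non-zero multiples of $T(F_k,G_l)$ over the critical pairs, of \eqref{defect} over the critical defects, and of a term in the $y$-coordinates alone. We sort its monomials by the indices of $I$ that occur in $\xi$ and $\eta$. The letter $\gamma$, with or without decorations, denotes non-zero constants.

\smallskip\noindent\emph{Three indices.} This case concerns only $d=3$. View the three indices as a triangle whose edges are the forms $\ell_{ij}$. By \eqref{power}, the contributions are $[\ell_{ij},\ell_{ik}]^4$ times polynomials in the position variable. They come from pairs $(F^{ij},F^{ik})$ and $(F^{ij},F^\Gamma)$.

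Suppose that no edge lies in a Gaudin class. Let $q_1\leq q_2\leq q_3$ be the orders of the three series $F^{ij}$, with edges $\ell_1,\ell_2,\ell_3$. A critical pair contributes $\gamma\ell_r^{q_r-5}\ell_s^{q_s-5}$. If there is one, the pair $(1,2)$ is critical. Since $q_3\geq q_2\geq7$ by (a), it is the only one that survives on $\ell_3=0$. This is a contradiction.

Suppose that some edge lies in a Gaudin class $\Gamma$. Each non-zero series $F^{ij}$ of the triangle is then linked to $F^\Gamma_5$. It has order at least $N-3\geq7$, so no pair of such series is critical. A critical pair $(F^{ij},F^\Gamma)$ contributes $\gamma(\beta_{ik}-\beta_{jk})\ell_{ij}^{N-8}$, where $k$ is the third vertex. The three powers $\ell_{ij}^{N-8}$ are linearly independent, and $\beta_{ik}\neq\beta_{jk}$ when $k\in\Gamma$.

It follows that no pair $(F^{ij},F^{ik})$ is critical, and that $(F^{ij},F^\Gamma)$ can be critical only if $\Gamma=\{i,j\}$. In that case $\nabla\ell_{ij}\cdot\nabla F_5^\Gamma$ is a quartic divisible by $\ell_{ij}$, so the pair contributes zero. But then $\alpha_i\neq\alpha_j$ by \eqref{E2}, and $F^{ij}$ is a critical defect. This is excluded next.

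\smallskip\noindent\emph{Two indices $i,j$.} The contractions in $y$ contribute $P_{ij}^{d+1}\Sigma$, where
\[
\Sigma=\sum_{k+l=N+2}\gamma_{kl}\,(\nu_{i,k}\cdot\nu_{j,l})\,u_i^{k-d-2}u_j^{l-d-2}
\]
is even in $u_j$. If $d\geq5$ there is nothing else, and all these scalar products vanish.

Let $d=3$ and $\ell=\ell_{ij}$. Put $q=5$ if $i$ and $j$ lie in the same Gaudin class, and otherwise let $q$ be the order of $F^{ij}$. If $q=\infty$, again only $\Sigma$ occurs. If $q$ is finite, the series $F^i$ and $F^j$ have order at least $k=N+2-q$. Write $F^i_k=(a_iu_i+y_i)u_i^{k-1}$ with $y_i$ linear in $y$, and similarly for $j$. The terms in which the $y$-coordinates of $\xi,\eta$ occur are
\[
P_{ij}^3\,\ell^{q-5}\big(\gamma[\ell,y_i]u_i^{k-5}+\gamma'[\ell,y_j]u_j^{k-5}\big).
\]
If $k=5$, the forms $y_i$ and $y_j$ are orthogonal by (c). Hence $y_i=y_j=0$ in all cases. The coefficient of $P_{ij}^4$ now gives
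\begin{equation}\label{two}
\ell^{q-5}\big(\gamma a_iu_i^{k-5}+\gamma'a_ju_j^{k-5}\big)+a_0\,\ell^{N-8}+\Sigma=0,
\end{equation}
where $a_0\neq0$ exactly when $F^{ij}$ is a critical defect.

If $q=5$, then $k=N-3\geq7$, and the vectors $\nu_{i,l}$ and $\nu_{j,l}$ vanish for $7\leq l\leq k$. So $\Sigma=0$. The three remaining powers in \eqref{two} are independent, whence $a_i=a_j=a_0=0$.

If $q\geq7$, the first two terms of \eqref{two} cannot both be present. Indeed, $a_0\neq0$ implies $k=5$, and then $a_i=a_j=0$ by (b). The term that is present is divisible by $(u_i-u_j)^2$. Being equal to $-\Sigma$, it is also divisible by $(u_i+u_j)^2$. But a non-zero binomial $\alpha u_i^r+\alpha'u_j^r$ has no double zero at $u_i=-u_j$. Thus $a_i=a_j=a_0=0$, and $\Sigma=0$ term by term.

\smallskip\noindent\emph{One index $i$.} The contribution is
\[
\sum_k\gamma_k\,u_i^{k-d-2}D_{u_i}^{d+1}\partial_{\nu_{i,k}}F^Z_{N+2-k}.
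\]
The powers of $u_i$ are distinct, and $D_{u_i}^{d+1}$ is injective on forms in $y$ of degree at least $d+1$. Hence every $\partial_{\nu_{i,k}}F^Z_{N+2-k}$ vanishes.

\smallskip
Nothing is therefore critical, and \eqref{sup} reduces to
\[
A(F^Z)_N+\langle R_N\rangle+B(W_d,R_{N+2-d})=0 .
\]
The last two terms vanish for $a,b\in Z$, so $A(F^Z)_N=0$. Lemma \ref{linear} then gives $R_{N+2-d}\in\mathcal N_{N+2-d}$. Thus $R_{N+2-d}=0$, and finally $R_N=0$. This contradicts the definition of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{infinite}, $R=0$, no $F^{ij}$ is defective, and $F^Z$ is isochronous. Each index of $I$ belongs to at most one non-zero summand $F$, and \eqref{orth} holds for all $k$ and $l$. So \eqref{decomp} exhibits $W$ as an orthogonal sum of blocks and of $F^Z$. The latter depends on fewer than $n$ variables, and the formal statement follows by induction on $n$.

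If $V$ is analytic, each block is a restriction of $K$ and is analytic. It remains to see that the data of a non-zero developable block converge. On the line $z=t\,\nn(0)$, the non-zero analytic vector $K''\nn(0)$ is proportional to $\nn(s^2)$. Hence $\nn(s^2)$ and $s=\nn\cdot z=t+\cdots$ are analytic in $t$. It follows that $\nn$ and $c$ are analytic.
\end{proof}

\begin{remark}
By Lemma \ref{jets}, the quintic term of a Gaudin block couples all of its coordinates. These blocks are thus not orthogonal sums of smaller ones, and their cubic terms show that they are not developable.
\end{remark}

\section{Characterization of the generic system}

\subsection{The classical problem}
Let $U$ be analytic near a critical point $\omega\in S^{n-1}$ with $U(\omega)>0$. We say that $U$ \emph{has the periods of the generic system} if every non-constant motion of energy $E$ close to the equilibrium has minimal period $\pi/\sqrt{2E}$. Extend $U$ to a homogeneous function of degree $-2$. Let $e$ be the positive multiple of $\omega$ with $|e|^4=8U(\omega)$, and put
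\begin{equation}\label{cone}
V=\tfrac18|X|^2+U(X)-\tfrac14|e|^2,\qquad X=x+e .
\end{equation}
Along a motion in $V$, the angular part moves in the potential $U$ with respect to the time $\int dt/|X|^2$. The function $|X|^2$ is a sinusoid of period $2\pi$ plus a constant, and the product of its extreme values is $8E$, where $E$ is the angular energy. Hence $\int_0^{2\pi}dt/|X|^2=\pi/\sqrt{2E}$. So $U$ has the periods of the generic system exactly when $V$ has unit Hessian and is isochronous.

\begin{lemma}\label{homog}
A potential $V=\frac12|x|^2+O(|x|^3)$ has the form \eqref{cone}, with $U$ homogeneous of degree $-2$, if and only if its shear function satisfies \eqref{HJ} with $\tau=1$. In that case $U=\frac18|\bar X|^2$, where $\bar X=X-2z$.
\end{lemma}
\begin{proof}
Regard $z=\nabla S$ as a function of $x$, and let
\[
\psi=X\cdot z-\tfrac12|X|^2+\tfrac12|e|^2=\tfrac12\big(|z|^2-2e\cdot\nabla K-|\nabla K|^2\big).
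\]
Then
\[
z\cdot\nabla\psi+\psi=2V+X\cdot\nabla V-\tfrac12(|X|^2-|e|^2).
\]
The right-hand side vanishes exactly when $U$ is homogeneous of degree $-2$. The left-hand side vanishes only if $\psi=0$, as its lowest term shows. Finally, $\psi=0$ means $X\cdot\bar X=|e|^2$, while $V=\frac18|X-\bar X|^2$.
\end{proof}

\begin{theorem}\label{sphere}
The analytic potentials on $S^{n-1}$ with the periods of the generic system are the restrictions of the orthogonal sums of the following functions:
\begin{enumerate}[\rm(i)]
\item $a/X^2$ on a line, with $a>0$;
\item $g(\varphi)/\rho^2$ on a plane with polar coordinates $(\rho,\varphi)$, where $g$ is a well with positive minimum and period function $\pi/\sqrt{2E}$;
\item $\frac18|\bar X|^2$ on a space of dimension at least $3$, where $\bar X(X)$ is the solution near $X=\bar X=v$ of
\[
X_i\bar X_i-\frac14\sum_{j\neq i}\frac{(X_i\bar X_j-X_j\bar X_i)^2}{\varepsilon_i-\varepsilon_j}=v_i^2,
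\]
with distinct $\varepsilon_i$ and non-zero $v_i$.
\end{enumerate}
The equilibrium is the direction of the minimum point of $\frac18|X|^2+U$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{main} to \eqref{cone}. By Lemma \ref{homog}, each block satisfies \eqref{HJ} with $\tau=1$ and with the projection of $e$ on its subspace. In lowest order this gives $K_3''(e)=1$. A developable block is therefore one-dimensional, and it equals $k_{e,1}$. A planar block is a cone \eqref{cone} over a circle, which gives (ii). A Gaudin block cannot be of type \eqref{G2}, whose cubic term does not involve $y$. It is thus of type \eqref{G1}, and comparison with the trace of \eqref{G1} gives $\tau=1$. Substituting $z=(X-\bar X)/2$, $C=(X+\bar X)/2$ and $\sigma=1$ in \eqref{gaudin} gives (iii). Conversely, each listed function has an isochronous cone, and so do their orthogonal sums.
\end{proof}

The generic system is recovered from (iii) when all the differences $\varepsilon_i-\varepsilon_j$ tend to infinity.

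\subsection{The quantum problem}
Consider $-\frac{\hbar^2}2\Delta+V$ with Dirichlet conditions on a small ball about the minimum. Modulo $O(\hbar^\infty)$, each eigenvalue depends only on the germ of $V$. We say that $V$ \emph{has the oscillator spectrum} if, for some function $E_0$, the eigenvalues in increasing order are
\[
E_0(\hbar)+k\hbar+O(\hbar^\infty),\qquad k=0,1,2,\dots,
\]
the $k$-th value being taken $\binom{k+n-1}{n-1}$ times. No uniformity in $k$ is required. The Dunkl oscillator has this property, since it has it exactly on the orthant.

We use the semiclassical Birkhoff normal form \cite[Sections 2--4]{CVN}. Give $x$ and $p$ the weight $1$ and $\hbar$ the weight $2$, and let $H_2=\frac12(|p|^2+|x|^2)$. There is a real formal Weyl symbol $\chi$ of weight at least $3$ such that $\exp(\frac i\hbar\operatorname{ad}\chi)$ takes $H_2+W$ to $H_2+\sum_{m\geq2}N_m$, where $N_m$ is real, has weight $2m$ and commutes with $H_2$. Modulo $O(\hbar^\infty)$, the $k$-th cluster of eigenvalues is the spectrum of this normal form on the $k$-th eigenspace of $H_2$.

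On that eigenspace $N_m$ acts as $\hbar^m$ times a Hermitian matrix. By considering the first $N_m$ that depends on $(x,p)$, one sees that $V$ has the oscillator spectrum if and only if any such normal form is $H_2+c(\hbar)$, where $c=c_2\hbar^2+\cdots$.

\begin{theorem}\label{quantum}
An analytic potential $V=\frac12|x|^2+O(|x|^3)$ has the oscillator spectrum if and only if, in suitable orthonormal coordinates, it is a sum of terms $\frac12x_i^2$ and $\frac18(X_i-e_i^2/X_i)^2$ with $X_i=x_i+e_i$.
\end{theorem}
\begin{proof}
These sums have the oscillator spectrum. Conversely, suppose that $V$ has it. Setting $\hbar=0$ in the normal form shows that $V$ is isochronous. Normal forms add over orthogonal sums, so we may assume that $K$ is a single non-zero block.

\smallskip\noindent\emph{A heat invariant.} As in \cite{DHV}, we use the first two semiclassical trace invariants. The heat trace has the expansion
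\[
(2\pi\hbar^2t)^{-n/2}\int e^{-tV}\Big(1-\frac{\hbar^2t^3}{24}|\nabla V|^2+\cdots\Big)dx .
\]
Laplace's method turns it into a formal series in $\hbar$ and $1/t$ that depends only on the Taylor series of the symbol. This series is invariant under the conjugation, since $\chi$ can be realized by a compactly supported symbol. It thus equals $e^{-tc(\hbar)}(2\sinh\frac{\hbar t}2)^{-n}$. Comparing the terms in $\hbar^2$ and passing to the variable $z$, one gets
\begin{equation}\label{heat}
\Phi(K):=\mathbb E\Big[\,|(1+K'')^{-1}z|^2\det(1+K'')\Big]=\frac nt+\frac{24c_2}{t^2}.
\end{equation}
Here $\mathbb E$ is the Gaussian mean with covariance $1/t$, applied term by term.

The functional $\Phi$ is $O(n)$-invariant, and it is additive over orthogonal sums of isochronous functions. On odd $K$ its linear part vanishes. Its quadratic part, evaluated at a multiple $\delta\neq0$ of the $k$-th power of a linear form, is $\mathbb E|\delta''z|^2$. This is a positive multiple of $t^{1-k}$. A block of order $d\geq5$ is developable, so its lowest term is such a power and \eqref{heat} fails. Hence $d=3$.

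\smallskip\noindent\emph{A linear condition.} Let $K^0=\sum_{i\in I}k_{e_i,1}(z_i)$, and suppose that $K\neq K^0$. By Lemma \ref{linear}, their first difference $\delta$ has the form \eqref{kernel}, with odd $k\geq5$. Let $F=W-W[K^0]$, and conjugate by the symbol $\chi$ that normalizes $H_2+W[K^0]$. The term $F_k$ can then be removed without affecting the weight $k+1$. Up to a constant, the normal form in that weight is the average of $F_{k+1}+\frac i\hbar[\chi_3,F_k]$.

The part of $\chi_3$ that is cubic in $p$ is a non-zero multiple of $W_3(p)$, because $x^2p+\frac23p^3$ has time derivative $-x^3$ along the harmonic flow. By Moyal's formula, the coefficient of $\hbar^2$ in the normal form is then a non-zero multiple of the average of $\sum_im_i^{-2}\partial_{u_i}^3\delta$. This form has even degree $k-3\geq2$, so it must vanish. In the notation of \eqref{kernel},
\[
a_i=0,\qquad\nu_i=0,\qquad b_{ij}(m_i-m_j)=0 .
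\]
A developable block has $|I|=1$ and vanishes on $Z$, which would give $\delta=0$. A block \eqref{G2} has $k=5$ and $\nu_i\neq0$. So $K$ is planar or of type \eqref{G1}. In both cases $\alpha_i=-3\tau$ by \eqref{HJ}. Hence $\tau=1$, and all the $e_i$ are equal.

\smallskip\noindent\emph{The planar case.} Write $K=K^0+\delta^1+\delta^2$, where $\delta^1$ solves $(e+\nabla K^0)\cdot\nabla\delta^1=0$ and agrees with $K-K^0$ on $e^\perp$. Then $\delta^1$ starts with $\delta=b_{12}\ell_{12}^k$. By \eqref{HJ}, the odd series $\delta^2$ has order at least $2k-1$, so it affects $\Phi$ only from $t^{-k}$ on. The exchange of $z_1$ and $z_2$ fixes $K^0$ and changes the sign of $\delta^1$, so the terms of $\Phi$ that are linear in $\delta^1$ vanish. Therefore
\begin{equation}\label{planarheat}
\Phi(K)-\Phi(K^0)=\mathbb E|\delta''z|^2+O(t^{-k}).
\end{equation}
Since $K^0$ also satisfies an identity \eqref{heat} and $k\geq5$, this is a contradiction.

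\smallskip\noindent\emph{The Gaudin case.} Continue the perturbation series \eqref{pert} to third order. It shows that $K_5$ and $K_7$ are polynomials of degrees at most $1$ and $2$ in the $\beta_{ij}=3/(\rho_i-\rho_j)$. The coefficient of $t^{-4}$ in $\Phi(K)$ is then a polynomial of degree at most $2$ in the $\beta_{ij}$. It is symmetric in the $\rho_i$, since the $e_i$ are equal. Symmetrization annihilates the linear terms, the products $\beta_{ij}\beta_{kl}$ with four distinct indices and, by \eqref{E1}, the products $\beta_{ij}\beta_{ik}$ with three. The coefficient thus equals $\gamma_0+\gamma_1\sum_{i<j}\beta_{ij}^2$.

When all the differences $\rho_i-\rho_j$ tend to infinity, $K$ tends to $K^0$, so $\gamma_0=0$. When all except $\rho_1-\rho_2$ do, $K$ tends to the sum of a planar block with $k=5$ and of functions $k_{e_i,1}$. Then \eqref{planarheat} gives $\gamma_1>0$. This contradicts \eqref{heat}, and so $K=K^0$.
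\end{proof}

\begin{corollary}
Let $U$ be analytic near a non-degenerate positive minimum on $S^{n-1}$. Suppose that the Dirichlet eigenvalues of $-\frac{\hbar^2}2\Delta_{S^{n-1}}+U$ on a small cap about the minimum are
\[
\tfrac12\big(L(\hbar)+2k\hbar\big)^2-\tfrac18\hbar^2(n-2)^2+O(\hbar^\infty),\qquad k=0,1,2,\dots,
\]
for some $L(\hbar)>0$, the $k$-th value being taken $\binom{k+n-2}{n-2}$ times. Then, after a rotation, $U=\sum_ia_i/X_i^2$ with all $a_i>0$. In particular, the operator commutes with a realization of the Racah algebra $R(n)$.
\end{corollary}
\begin{proof}
Separating the radial variable shows that \eqref{cone} has the eigenvalues $\frac12L+\hbar(j+k+\frac12)+O(\hbar^\infty)$ with $j\geq0$. Its Hessian is therefore the identity, and it has the oscillator spectrum. Apply Theorem \ref{quantum}. By Lemma \ref{homog} there is no term $\frac12x_i^2$, and the $e_i$ are the coordinates of $e$. The last assertion is the result of \cite[Section 4.1]{DGVV}.
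\end{proof}

\section{Conclusion}
All analytic potentials whose small oscillations share one minimal period have been found in every dimension, together with all analytic wells on the sphere that have the periods of the generic superintegrable system. For $n\geq3$ the answer contains algebraic potentials governed by the Gaudin Hamiltonians. The quantum problem is rigid: the oscillator spectrum characterizes the $\mathbb{Z}_2^n$ Dunkl oscillator and its harmonic limits, and the corresponding spectrum on the sphere characterizes the generic system. Two related problems are not covered here. One concerns unequal commensurate frequencies, as in the Calogero--Moser systems. The other concerns different dependences of the period on the energy, as in the Kepler problem.

\end{document}
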